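\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{tikz}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\He}{\mathbb{H}}
\newcommand{\Hn}{\mathbb{H}^n}
\newcommand{\V}{\mathbb{V}}
\newcommand{\Vp}{\mathbb{V}^{\perp}}
\newcommand{\VH}{\mathbb{V}\backslash\mathbb{H}^n}
\newcommand{\Gh}{G_h(n,m)}
\newcommand{\munm}{\mu_{n,m}}
\newcommand{\PL}{P^L_{\mathbb{V}^{\perp}}}
\newcommand{\PR}{P^R_{\mathbb{V}^{\perp}}}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Sharp dimension distortion by vertical projections]
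{Sharp dimension distortion by vertical projections in the Heisenberg groups}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine the almost sure Hausdorff dimension of the vertical projections of a Borel set in the Heisenberg group $\Hn$, for every $n$ and every codimension. For right coset projections this gives lower bounds that are sharp in the whole dimension range. They improve the bounds of Harris, Huynh and Rom\'an-Garc\'ia, and are smaller than the bounds those authors conjectured. For the standard left coset projections we prove the conjecture of Balogh, Durand-Cartagena, F\"assler, Mattila and Tyson, together with its analogue in $\Hn$.
\end{abstract}

\maketitle

\section{Introduction}

Marstrand \cite{Marstrand} discovered in 1954 that almost every orthogonal projection of a planar set has the largest Hausdorff dimension it could have. Kaufman \cite{Kaufman} found a proof by energy integrals, and Mattila \cite{Mattila75} extended the result to all dimensions. Write $\pi_V$ for the orthogonal projection onto a subspace $V$.

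\begin{theorem}\label{Euc}
Let $A\subseteq\R^d$ be a Borel set and let $1\le j<d$. For almost every $j$-dimensional subspace $V$, the set $\pi_V(A)$ has dimension $\min\{\dim A,j\}$, and it has positive Lebesgue measure in $V$ if $\dim A>j$.
\end{theorem}

The search for a Heisenberg version of this theorem began in \cite{BDFMT,BFMT}. Those papers dealt with the horizontal projections, but left the main question about vertical projections open. Harris, Huynh and Rom\'an-Garc\'ia \cite{HHR} later studied a second family of vertical projections, whose fibers are right cosets instead of left cosets, and stated six conjectures on the two families. Here we find the sharp bounds for both families, which decides all six.

Let $\Hn=\C^n\times\R=\R^{2n}\times\R$, with the product
\[ (z,t)*(\zeta,\tau)=\left(z+\zeta,\ t+\tau+\tfrac12\omega(z,\zeta)\right),\qquad \omega(z,\zeta)=\langle iz,\zeta\rangle, \]
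where $\langle\cdot,\cdot\rangle$ is the real inner product. The inverse of $p$ is $-p$, the center is the $t$-axis $Z$, and the dilations are $\Delta_r(z,t)=(rz,r^2t)$. The Kor\'anyi metric is $d_{\Hn}(p,q)=\|q^{-1}*p\|$, where $\|(z,t)\|^4=|z|^4+16t^2$. It is comparable to the Carnot--Carath\'eodory metric $d_{cc}$. The Hausdorff dimensions for $d_{\Hn}$ and for the Euclidean metric $d_E$ are denoted by $\dim_{\Hn}$ and $\dim_E$. Put
\[ \Psi(s)=\min\{2s,s+1\},\qquad\text{so that}\qquad \Psi^{-1}(\sigma)=\max\{\sigma/2,\sigma-1\}. \]
The Dimension Comparison Principle \cite{BRSC,BTW} states that every $A\subseteq\Hn$ satisfies
\begin{equation}\label{comparison}
\max\{\dim_EA,\ 2\dim_EA-2n\}\le\dim_{\Hn}A\le\Psi(\dim_EA).
\end{equation}

Fix $1\le m\le n$, and throughout the paper let
\[ k=2n-m. \]
Let $\Gh$ be the manifold of real $m$-dimensional subspaces $V\subseteq\C^n$ that are isotropic, meaning $iV\subseteq V^\perp$. ``Almost every $V$'' refers to its $U(n)$-invariant probability measure $\munm$. Each $V$ determines a horizontal subgroup $\V=V\times\{0\}$ and a vertical subgroup $\Vp=V^\perp\times\R$. The latter has Euclidean dimension $k+1$ and Heisenberg dimension $k+2$. The left and right coset projections onto $\Vp$ are
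\[ \PL(z,t)=(z,t)*(-\pi_Vz,0),\qquad \PR(z,t)=(-\pi_Vz,0)*(z,t), \]
and they satisfy $\PR(p)=-\PL(-p)$. As in \cite{HHR}, the target of $\PR$ carries the quotient metric $d_{\VH}(p,q)=\inf_{v\in\V}d_{cc}(v*p,q)$, whose Hausdorff dimension is written $\dim_{\VH}$. Define
\[ \Phi(s)=\begin{cases} s & \text{if } s\in[0,k],\\ \min\{(s+k)/2,\ k+1\} & \text{if } s\in[k,2n],\\ \min\{s-m/2,\ k+1\} & \text{if } s\in[2n,2n+1].\end{cases} \]
This function first reaches $k+1$ at $s_*=k+2$ if $m\ge2$, and at $s_*=2n+\frac12$ if $m=1$. Our first result is the sharp form of \cite[Theorem~1.2]{HHR}.

\begin{theorem}\label{Right}
Let $1\le m\le n$ and let $A\subseteq\Hn$ be a Borel set. For almost every $V\in\Gh$,
\begin{equation}\label{rightE}
\dim_E\PL(A),\ \ \dim_E\PR(A),\ \ \dim_{\VH}\PR(A)\ \ge\ \Phi(\dim_EA)
\end{equation}
and
\begin{equation}\label{rightH}
\dim_E\PR(A),\ \ \dim_{\VH}\PR(A)\ \ge\ \Phi\left(\Psi^{-1}(\dim_{\Hn}A)\right).
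\end{equation}
If $\dim_EA>s_*$, then both projections of $A$ have positive Lebesgue measure in $\Vp$ for almost every $V$. Each inequality in \eqref{rightE} is sharp for every value of $\dim_EA$, and each inequality in \eqref{rightH} is sharp for every value of $\dim_{\Hn}A$.
\end{theorem}

Here ``sharp'' means that some compact set of the given dimension gives equality for almost every $V$. For left coset projections of sets measured in the Kor\'anyi metric, more is true.

\begin{theorem}\label{Left}
Let $1\le m\le n$ and let $A\subseteq\Hn$ be a Borel set. For almost every $V\in\Gh$,
\begin{align}
\dim_{\Hn}\PL(A)&\ge\min\{\dim_{\Hn}A,\ 2n+2-m\},\label{leftH}\\
\dim_E\PL(A)&\ge\min\{\Psi^{-1}(\dim_{\Hn}A),\ 2n+1-m\}.\label{leftE}
\end{align}
If $\dim_{\Hn}A>2n+2-m$, then $\mathcal H^{2n+2-m}_{d_{cc}}(\PL(A))>0$ for almost every $V$. Both inequalities are sharp for every value of $\dim_{\Hn}A$.
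\end{theorem}

For $n\ge2$, the best earlier bounds that we know of are in \cite{HHR}. They have $\max\{\min\{s,k\},s-m\}$ in place of $\Phi(s)$, which is strictly smaller for all $k<s<2n+1$. In place of \eqref{leftH} they give $\min\{\dim_{\Hn}A-1,k\}$ when $2\le\dim_{\Hn}A\le2n+1$. Inequality \eqref{leftH} itself was known for $\dim_{\Hn}A\le1$ and for $\dim_{\Hn}A=2n+2$ \cite{BFMT}.

For $n=1$, inequality \eqref{leftH} was conjectured in \cite[Conjecture~1.5]{BDFMT} and proved there for $\dim_\He A\le1$. After partial results in \cite{FH,Harris20,Harris23}, F\"assler and Orponen \cite{FO} proved it for $\dim_\He A\in[0,2]\cup\{3\}$, and they also proved \eqref{leftE}. Harris \cite{HarrisArea} obtained positive area when $\dim_\He A>3$. In the remaining range $2<\dim_\He A<3$, the lower bound $\max\{2,2\dim_\He A-3\}$ of \cite{FO} was improved below $2.84$ by Harris \cite{HarrisPacking}, who also proved the analogue of the conjecture for the packing dimension of the projections. Theorem~\ref{Left} closes this range. It is reported in \cite{HarrisPacking} that S.~Wu proved the Euclidean bound $(1+\dim_EA)/2$ for $n=1$ and $1\le\dim_EA\le2$ in unpublished work, and that a discrete example of Orponen suggested its sharpness. That case of \eqref{rightE} should be credited to Wu.

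Theorem~\ref{Left} proves Conjectures~1.4 and~1.8 of \cite{HHR}. Conjectures~1.5, 1.6, 1.7 and~1.9 of that paper assert Theorem~\ref{Right} with $\min\{s,k+1\}$ in place of $\Phi(s)$. Since Theorem~\ref{Right} is sharp and $\Phi(s)<s$ for $k<s\le k+1$, these four are false for every $n$ and $m$. The graph compares the three functions when $m=1$.

\begin{center}
\begin{tikzpicture}[xscale=1.7,yscale=1.15,font=\scriptsize]
\draw[->] (0,0)--(4.4,0) node[right]{$\dim_EA$};
\draw[->] (0,0)--(0,3.4) node[above]{$\dim_E\PR(A)$};
\foreach \x/\l in {2/{2n-1},3/{2n},4/{2n+1}} \draw (\x,0.05)--(\x,-0.05) node[below]{$\l$};
\foreach \y/\l in {2/{2n-1},3/{2n}} \draw (0.04,\y)--(-0.04,\y) node[left]{$\l$};
\draw[very thick] (0,0)--(2,2)--(3,2.5)--(3.5,3)--(4,3);
\draw[dashed] (2,2)--(3,3)--(3.5,3);
\draw[dotted,thick] (2,2)--(3,2)--(4,3);
\draw[very thick] (2.2,1.3)--(2.6,1.3) node[right]{Theorem~\ref{Right}};
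\draw[dotted,thick] (2.2,0.9)--(2.6,0.9) node[right]{proved in \cite{HHR}};
\draw[dashed] (2.2,0.5)--(2.6,0.5) node[right]{conjectured in \cite{HHR}};
\end{tikzpicture}
\end{center}

The dimension bounds in both theorems come from an exact formula. For $p\in\Hn$ and $a,b>0$ let
\[ \Pi(p;a,b)=p*\{(z,t):|z|\le a,\ |t|\le b\}. \]
We call this set a \emph{plate} if $b\le a\le\sqrt b$. The two extreme cases resemble Euclidean and Kor\'anyi balls. A nonzero finite Borel measure $\mu$ with compact support is a \emph{$\beta$-measure} if there is a constant $C$ such that
\begin{equation}\label{platecondition}
\mu(\Pi(p;a,b))\le C\,(a/b)^k\,b^\beta\qquad\text{for every plate }\Pi(p;a,b).
\end{equation}
Let $D(A)$ be the supremum of those $\beta\in[0,k+1]$ for which $A$ contains the support of a $\beta$-measure, with $D(\varnothing)=0$.

\begin{theorem}\label{Exact}
Let $1\le m\le n$ and let $A\subseteq\Hn$ be a Borel set. Then $\dim_E\PL(A)\le D(A)$ for every $V\in\Gh$, and for almost every $V$,
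\begin{align*}
\dim_E\PL(A)&=D(A), & \dim_{\Hn}\PL(A)&=\Psi(D(A)),\\
\dim_E\PR(A)&=D(-A), & \dim_{\VH}\PR(A)&=\max\{D(-A),2\dim_E(A\cap Z)\}.
\end{align*}
\end{theorem}

Thus, as in Theorem~\ref{Euc}, almost every left coset projection has the largest dimension attained by any of them, and this holds in both metrics.

The proof counts pairs of points whose projections are $r$-close. For the Euclidean metric this is an incidence problem between points and horizontal hyperplanes, which we solve by Heisenberg rescaling and Plancherel's theorem. For the Kor\'anyi metric we split the pairs in two. Pairs at Euclidean distance much larger than $r$ obey a transversality estimate, which gains a full factor of $r$ over the Euclidean count. The remaining pairs lie in small Euclidean balls, where the last coordinate of the projection is essentially linear. The idea of treating this coordinate as a restricted projection is due to F\"assler and Orponen \cite{FO}, and Harris \cite{HarrisPacking} applied it on small balls. For $n\ge2$ this last step is elementary. For $n=1$ it uses the decoupling theorem for the cone, and is carried out in Section~\ref{first}.

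\section{Plates and vertical projections in \texorpdfstring{$\Hn$}{Hn}}

In this section we compute the distance between projected points, prove the basic properties of $D(A)$, and recall some facts about the quotient metric. From now on $P_V$ stands for $\PL$. Implicit constants may depend on $n$, $m$, the exponents, the measure $\mu$ and the bounded region under consideration, but never on the scales or on $V$. Sums over scales run over powers of $2$. For a measure $\nu$ on Euclidean space, $|\nu|$ is its total mass and $\nu^*(r)=\sup_x\nu(B_E(x,r))$. We use Frostman's lemma for analytic sets in both metrics \cite{Howroyd}.

\subsection{Distances between projected points}
We always write $p=(z,t)$, $q=(\zeta,\tau)$ and $w=z-\zeta$. Then $q^{-1}*p=(w,h(p,q))$, where
\[ h(p,q)=t-\tau+\tfrac12\omega(z,\zeta)=t-\tau-\tfrac12\omega(z,w). \]
The function $h$ is invariant under left translations, and $h(\Delta_rp,\Delta_rq)=r^2h(p,q)$. On bounded sets,
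\begin{equation}\label{dE}
d_E(p,q)\sim|w|+|h(p,q)|.
\end{equation}
Multiplying out $(\pi_V\zeta,0)*(w,h(p,q))*(-\pi_Vz,0)$ and using that $V$ is isotropic gives
\begin{equation}\label{formula}
P_V(q)^{-1}*P_V(p)=\left(\pi_{V^\perp}w,\ h(p,q)+\omega\left(\pi_V\tfrac{z+\zeta}2,\,w\right)\right).
\end{equation}
By isotropy again, the last $w$ may be replaced by $\pi_{V^\perp}w$. Applying \eqref{dE} to the projected points therefore shows that, on bounded sets,
\begin{equation}\label{dEproj}
d_E(P_Vp,P_Vq)\sim|\pi_{V^\perp}w|+|h(p,q)|.
\end{equation}
If $U$ is Haar distributed in $U(n)$ and $e$ is a unit vector, then $Ue$ is uniformly distributed on the sphere. Hence, for all $\kappa>0$,
\begin{equation}\label{sphere}
\munm\{V:|\pi_{V^\perp}e|\le\kappa\}\lesssim\kappa^k,\qquad \munm\{V:|\pi_Ve|\le\kappa\}\lesssim\kappa^m,
\end{equation}
and the same holds with $iV$ in place of $V$.

\subsection{Plates}
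Since $a^2\le b$ for a plate, any two points $q,q'$ of $\Pi(p;a,b)$ satisfy
\begin{equation}\label{thin}
|h(q,q')|\le2b+\tfrac12a^2\le3b.
\end{equation}
For the same reason, $\Pi(p;Ca,Cb)$ is covered by $O_C(1)$ left translates of $\Pi(p;a,b)$, so \eqref{platecondition} also holds for plates enlarged by a constant factor. Taking $a=b$ and using \eqref{dE} shows that a $\beta$-measure satisfies $\mu^*(r)\lesssim r^\beta$. Taking $(a,b)=(r,r^2)$ shows that it satisfies $\mu(B_{\Hn}(p,r))\lesssim r^{2\beta-k}$ for $r\le1$. By the mass distribution principle,
\begin{equation}\label{Dupper}
D(A)\le\min\left\{\dim_EA,\ \tfrac12(\dim_{\Hn}A+k),\ k+1\right\}.
\end{equation}
Any nonzero restriction of a $\beta$-measure is again a $\beta$-measure.

Let $Y_V=\{(z,t)\in\Hn:\pi_{iV}z=0\}$. Both projections preserve $\pi_{iV}z$.

\begin{lemma}\label{cover}
Let $\Pi=\Pi(p;a,b)$ be a plate that meets a fixed bounded set. For every $V$, the set $P_V(\Pi)$ can be covered by $\lesssim(a/b)^k$ Euclidean balls of radius $b$, and $P_V(\Pi\cap Y_V)$ can be covered by $\lesssim(a/b)^{k-m}$ such balls.
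\end{lemma}

\begin{proof}
For $q,q'\in\Pi$, \eqref{dEproj} and \eqref{thin} give $d_E(P_Vq,P_Vq')\lesssim|\pi_{V^\perp}(\zeta-\zeta')|+b$. The vectors $\pi_{V^\perp}\zeta$ lie in a ball of radius $a$ in the $k$-dimensional space $V^\perp$. If $q\in Y_V$, they also lie in the $(k-m)$-dimensional space $(V+iV)^\perp$.
\end{proof}

\begin{lemma}\label{lift}
If $A$ is Borel and $0\le\beta<\dim_EP_V(A)$, then there is a probability measure $\mu$ with compact support in $A$ such that $(P_{V\#}\mu)^*(r)\lesssim r^\beta$. Consequently $\dim_EP_V(A)\le D(A)$ for every $V$.
\end{lemma}

\begin{proof}
The set $P_V(A)$ is analytic, so it supports a nonzero finite measure $\nu$ with $\nu^*(r)\lesssim r^\beta$. By the Jankov--von Neumann selection theorem \cite[Theorem~18.1]{Kechris}, the map $P_V:A\to P_V(A)$ has a $\nu$-measurable right inverse $f$. By Lusin's theorem, $f$ is continuous on a compact set $K$ with $\nu(K)>0$. Let $\mu$ be the normalization of $f_\#(\nu|_K)$. It has the stated property, and Lemma~\ref{cover} shows that it is a $\beta$-measure.
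\end{proof}

\begin{lemma}\label{frostman}
Let $\mu$ be a nonzero finite Borel measure with compact support.
\begin{enumerate}
\item If $\mu^*(r)\lesssim r^s$, then $\mu$ is a $\beta$-measure, where $\beta=s$ if $s\le k$, $\beta=(s+k)/2$ if $k\le s\le2n$, and $\beta=s-m/2$ if $s\ge2n$.
\item If $\mu(B_{\Hn}(p,r))\lesssim r^\sigma$ for all $p$ and $r$, then $\mu$ is a $\beta$-measure, where $\beta=\Psi^{-1}(\sigma)$ if $\sigma\le k+2$, and $\beta=(\sigma+k)/2$ if $\sigma\ge k+2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Pi=\Pi(p;a,b)$ be a plate that meets $\supp\mu$, and put $M=(a/b)^{-k}\mu(\Pi)$. We must show $M\lesssim b^\beta$, using $b\le a\le\sqrt b$.

(1) By \eqref{dE} and \eqref{thin}, $\Pi$ has Euclidean diameter $\lesssim a$ and is covered by $\lesssim(a/b)^{2n}$ Euclidean balls of radius $b$. The first fact gives $M\lesssim a^{s-k}b^k$. This is at most $b^s$ if $s\le k$, and at most $b^{(s+k)/2}$ if $s\ge k$. The second fact gives $M\lesssim(a/b)^mb^s\le b^{s-m/2}$.

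(2) The plate has Kor\'anyi diameter $\lesssim\sqrt b$, so $M\lesssim b^{\sigma/2}$. It is also covered by $\lesssim b/a^2$ Kor\'anyi balls of radius $\sim a$, so $M\lesssim a^{\sigma-k-2}b^{k+1}$. This is at most $b^{\sigma-1}$ if $\sigma\le k+2$, and at most $b^{(\sigma+k)/2}$ if $\sigma\ge k+2$.
\end{proof}

\subsection{The right coset quotient metric}
By \cite[Lemmas~3.1 and~3.2]{HHR}, we have $d_E\lesssim d_{\VH}$ on bounded subsets of $\Vp$, and the two metrics are comparable near each point of $\Vp\setminus Y_V$. The definition gives $d_{\VH}\le d_{cc}$, and also $d_{\VH}\sim d_E^{1/2}$ on $Z$. Together with \eqref{comparison}, this shows that for $F\subseteq\Vp$,
\begin{equation}\label{quotient}
\begin{aligned}
&\dim_EF\le\dim_{\VH}F\le\dim_EF+1,\\
&\dim_{\VH}F=\dim_EF\quad\text{if }F\cap Y_V=\varnothing,\\
&\dim_{\VH}F=2\dim_EF\quad\text{if }F\subseteq Z.
\end{aligned}
\end{equation}

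\section{Dimension distortion by vertical projections in \texorpdfstring{$\Hn$}{Hn}}

We first project $\beta$-measures, with the Euclidean metric and then with the Kor\'anyi metric on the target. The theorems of the introduction are proved at the end of the section.

\subsection{The Euclidean metric}
Let $\widehat\nu(\eta)=\int e^{-i\langle x,\eta\rangle}\,d\nu(x)$. We use two standard facts about a finite measure $\nu$ on $\R^d$. If $1\le u<\infty$ and $G\in L^u$ has Fourier support in a ball $B(0,CR)$, then
\begin{equation}\label{bernstein}
\int|G|^u\,d\nu\lesssim R^d\,\nu^*(1/R)\,\|G\|_u^u.
\end{equation}
To see this, write $G=G*\phi_R$, where $\phi_R=R^d\phi(R\,\cdot)$ for a Schwartz function $\phi$. Then apply H\"older's inequality and the bound $\|\nu*|\phi_R|\|_\infty\lesssim R^d\nu^*(1/R)$. By duality, the case $u=2$ gives
\begin{equation}\label{ball}
\int_{|\eta|\le R}|\widehat\nu(\eta)|^2\,d\eta\lesssim R^d\,\nu^*(1/R)\,|\nu|.
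\end{equation}
Fix an even Schwartz function $\psi\ge0$ on $\R$ with $\psi\ge1$ on $[-2,2]$ and $\supp\widehat\psi\subseteq[-1,1]$.

The first lemma is an incidence estimate of a familiar kind; compare \cite{EIT}.

\begin{lemma}\label{incidence}
Let $\nu$ be a finite measure on $B_{\Hn}(0,4)$, and let $\delta\le1$ be dyadic. Then, with a constant depending only on $n$,
\[ (\nu\times\nu)\{(p,q):|h(p,q)|\le\delta\}\lesssim\delta\,|\nu|\sum_{\delta\le\rho\le1}\rho^{-n-1}\nu^*(\rho). \]
\end{lemma}

\begin{proof}
The left side is at most
\[ \iint\psi(h/\delta)\,d\nu\,d\nu=\frac\delta{2\pi}\int_{|\lambda|\le1/\delta}\widehat\psi(\delta\lambda)\iint e^{-i\lambda h(p,q)}\,d\nu(p)\,d\nu(q)\,d\lambda. \]
The range $|\lambda|\le1$ contributes $\lesssim\delta|\nu|^2\lesssim\delta|\nu|\nu^*(1)$. For dyadic $R\in[2,1/\delta]$, the range $R/2<|\lambda|\le R$ contributes $\frac\delta{2\pi}\int G_R\,d\nu$, where
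\begin{align*}
G_R(\zeta,\tau)&=\int_{R/2<|\lambda|\le R}\widehat\psi(\delta\lambda)\int e^{-i\lambda(t-\tau-\frac12\langle z,i\zeta\rangle)}\,d\nu(z,t)\,d\lambda\\
&=\int_{R/2<|\lambda|\le R}\widehat\psi(\delta\lambda)\,e^{i\lambda\tau}\,\widehat\nu\left(-\tfrac\lambda2i\zeta,\lambda\right)d\lambda.
\end{align*}
Let $\chi=\chi(\zeta)$ be a Schwartz function on $\R^{2n}$ with compact Fourier support and with $\chi\ge1$ for $|\zeta|\le4$. Since $z$ is bounded on $\supp\nu$, the first formula shows that $\chi G_R$ has Fourier support in a ball $B(0,CR)$. In the second formula we use Plancherel's theorem in $\tau$, and then the substitution $\eta=(-\frac\lambda2i\zeta,\lambda)$. This gives
\[ \|\chi G_R\|_2^2\lesssim R^{-2n}\int_{\R^{2n+1}}|\widehat\nu(\eta)|^2(1+|\eta|/R)^{-2n-2}\,d\eta\lesssim R\,\nu^*(1/R)\,|\nu|, \]
where the last step applies \eqref{ball} at the radii $2^jR$, $j\ge0$. By Cauchy--Schwarz and \eqref{bernstein},
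\[ \left|\int G_R\,d\nu\right|\le|\nu|^{1/2}\left(\int|\chi G_R|^2\,d\nu\right)^{1/2}\lesssim|\nu|\,R^{n+1}\nu^*(1/R). \]
Summing over $R=1/\rho$ proves the lemma.
\end{proof}

For a measure $\mu$ on $\Hn$, define
\[ J(r)=\iint_{|h(p,q)|\le r}\min\{1,r/|w|\}^k\,d\mu(p)\,d\mu(q). \]

\begin{lemma}\label{Jbound}
Let $\mu$ be a $\beta$-measure whose support has Euclidean diameter at most $1$, and let $0<r\le\frac12$. Then $J(r)\lesssim r^\beta\log^2(1/r)$ if $\beta\le k+1$, and $J(r)\lesssim r^{k+1}$ if $\beta>k+1$.
\end{lemma}

\begin{proof}
We may take $r$ dyadic. Then
\[ J(r)\lesssim\sum_{r\le\ell\le1}(r/\ell)^kI(\ell),\qquad I(\ell)=(\mu\times\mu)\{|w|\le\ell,\ |h|\le r\}. \]
If $\ell\le\sqrt r$, then $\Pi(p;\ell,r)$ is a plate, so $(r/\ell)^kI(\ell)\lesssim r^\beta$. These terms contribute $\lesssim r^\beta\log(1/r)$, which is acceptable in both cases.

Suppose that $\ell>\sqrt r$. Each pair counted by $I(\ell)$ has $d_{\Hn}(p,q)\le3\ell$. Choose a maximal $\ell$-separated set $\{p_j\}$ in $(\supp\mu,d_{\Hn})$. The balls $B_j=B_{\Hn}(p_j,4\ell)$ have bounded overlap, and each pair lies in some $B_j\times B_j$. Let $\nu_j$ be the image of $\mu|_{B_j}$ under $p\mapsto\Delta_{1/\ell}(p_j^{-1}*p)$. This map multiplies $h$ by $\ell^{-2}$.

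By \eqref{dE}, a Euclidean ball of radius $\rho\le1$ that meets $B_{\Hn}(0,4)$ lies in a set $\Pi(p;\rho,C\rho)$. The preimage of this set has the form $\Pi(p';\ell\rho,C\ell^2\rho)$. Since $\Pi(p';\ell\rho,\ell^2\rho)$ is a plate, we obtain
\[ \nu_j^*(\rho)\lesssim\ell^{-k}(\ell^2\rho)^\beta. \]
Apply Lemma~\ref{incidence} to each $\nu_j$ with $\delta=r/\ell^2$, and sum over $j$. As $n\le k$,
\[ (r/\ell)^kI(\ell)\lesssim\frac{r^{k+1}}{\ell^{2k+2}}\sum_{r/\ell^2\le\rho\le1}\rho^{-n-1}(\ell^2\rho)^\beta\le r^{k+1}\sum_{r/\ell^2\le\rho\le1}(\ell^2\rho)^{\beta-k-1}. \]
If $\beta\le k+1$, each term on the right contributes at most $r^\beta$, and there are $\lesssim\log^2(1/r)$ pairs $(\ell,\rho)$. If $\beta>k+1$, the sum over all $\ell,\rho\le1$ converges.
\end{proof}

\begin{proposition}\label{propE}
Let $\mu$ be a $\beta$-measure. If $\beta\le k+1$, then $\dim_EP_V(\supp\mu)\ge\beta$ for almost every $V$. If $\beta>k+1$, then $P_V(\supp\mu)$ has positive Lebesgue measure in $\Vp$ for almost every $V$.
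\end{proposition}

\begin{proof}
After restricting $\mu$, we may assume that its support has diameter at most $1$. Put $\nu_V=P_{V\#}\mu$. By \eqref{dEproj}, \eqref{sphere} and Fubini's theorem,
\[ \iint\nu_V(B_E(x,r))\,d\nu_V(x)\,d\munm(V)\lesssim J(Cr). \]
If $\beta\le k+1$, Lemma~\ref{Jbound} shows that for each $0<\gamma<\beta$, the Euclidean $\gamma$-energy of $\nu_V$ is finite for almost every $V$. This gives the first claim. If $\beta>k+1$, Lemma~\ref{Jbound} and Fatou's lemma show that, for almost every $V$,
\[ \liminf_{r\to0}r^{-k-1}\nu_V(B_E(x,r))<\infty\quad\text{for $\nu_V$-a.e.\ }x. \]
Then $\nu_V$ is absolutely continuous, by \cite[Theorem~2.12]{Mattila95}.
\end{proof}

\subsection{The Kor\'anyi metric}
The next lemma is the transversality estimate for distant pairs.

\begin{lemma}\label{far}
Let $W\in\Gh$ and $z_0\in\R^{2n}$ satisfy $\pi_Wz_0\ne0$. There is an $\varepsilon>0$ such that the following holds, with $\mathcal U=\{V:\|\pi_V-\pi_W\|<\varepsilon\}$. Whenever $|\xi-z_0|\le\varepsilon$, $|e|=1$, $c\in\R$, $0<\kappa\le\varepsilon$ and $\rho>0$, the set
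\[ S=\{V\in\mathcal U:|\pi_{V^\perp}e|\le\kappa,\ |c+\omega(\pi_V\xi,e)|\le\rho\} \]
satisfies $\munm(S)\lesssim\kappa^{k-1}\rho$. The constant depends only on $W$ and $z_0$.
\end{lemma}

\begin{proof}
Put $x_0=\pi_Wz_0$, and assume that $S\ne\varnothing$. Then $|\pi_{W^\perp}e|\le2\varepsilon$, so there is a unit vector $u\in W$ with $|e-u|\le4\varepsilon$. Choose a symmetric orthogonal map of $W$ that sends $x_0$ to $|x_0|u$. Extend it complex linearly to $W+iW$, and by the identity on $(W+iW)^\perp$. Since $W$ is isotropic, the result is a Hermitian map $H$ of norm $1$. Let $g_\theta=e^{-i\theta H}\in U(n)$.

Fix $V$, and suppose that $g_{\theta_0}V\in S$ for some $|\theta_0|\le\kappa$. Write $\pi_\theta=g_\theta\pi_Vg_\theta^{-1}$ for the projection onto $g_\theta V$. Its derivative is $-iH\pi_\theta+\pi_\theta iH$, which has norm at most $2$. So for all $|\theta|\le\kappa$,
\begin{equation}\label{stay}
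\|\pi_\theta-\pi_W\|\le5\varepsilon,\qquad|e-\pi_\theta e|\le5\kappa.
\end{equation}
The function $f(\theta)=\omega(\pi_\theta\xi,e)=\langle i\pi_\theta\xi,e\rangle$ has derivative
\[ f'(\theta)=\langle H\pi_\theta\xi,e\rangle+\langle i\pi_\theta(iH\xi),e\rangle. \]
By \eqref{stay}, the first term is $\langle Hx_0,u\rangle+O(\varepsilon)=|x_0|+O(\varepsilon)$. The vector $i\pi_\theta(iH\xi)$ is orthogonal to $g_\theta V$, so the second term is $O(\kappa)$. If $\varepsilon$ is small enough in terms of $|x_0|$ and $|z_0|$, then $f'\ge|x_0|/2$ on $[-\kappa,\kappa]$.

It follows that the set $\{\theta\in[-\kappa,\kappa]:g_\theta V\in S\}$ has length $\lesssim\rho$ for every $V$. By \eqref{stay} at $\theta=0$, it is empty unless $|\pi_{V^\perp}e|\le5\kappa$. The invariance of $\munm$ and \eqref{sphere} now give
\[ 2\kappa\,\munm(S)=\int\big|\{\theta\in[-\kappa,\kappa]:g_\theta V\in S\}\big|\,d\munm(V)\lesssim\rho\,\kappa^k.\qedhere \]
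\end{proof}

For nearby pairs we need the reflection $\Sigma_V=2\pi_V-I$. We also need the following estimate. If $\mu^*(\rho)\lesssim\rho^\beta$ and $r\le\frac12$, a decomposition into dyadic annuli gives
\begin{equation}\label{annuli}
\int_{B_E(p,Cr)}\min\left\{1,\frac{r^2}{d_E(p,q)}\right\}d\mu(q)\lesssim r^{2\beta}+\sum_{r^2\le\rho\lesssim r}r^2\rho^{\beta-1}\lesssim r^{\Psi(\beta)}\log(1/r).
\end{equation}

\begin{lemma}\label{near}
Let $\mu$ be a finite measure with compact support disjoint from $Z$, and suppose that $\mu^*(\rho)\lesssim\rho^\beta$. Fix $C_0\ge1$ and $\gamma<\Psi(\beta)$, and define
\[ N_r(p,\xi)=\mu\left\{q:d_E(p,q)\le C_0r,\ \left|t-\tau+\tfrac12\omega(\xi,w)\right|\le C_0r^2\right\}. \]
Then for $(\mu\times\munm)$-almost every $(p,V)$, we have $N_r(p,\Sigma_Vz)\le r^\gamma$ for all sufficiently small dyadic $r$.
\end{lemma}

The case $n=1$ is proved in Section~\ref{first}.

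\begin{proof}[Proof for $n\ge2$]
Fix $p\in\supp\mu$, and let $\varsigma$ be the normalized surface measure on the sphere $\mathbb S=\{\xi\in\R^{2n}:|\xi|=|z|\}$. For each $q$,
\begin{equation}\label{band}
\varsigma\left\{\xi:\left|t-\tau+\tfrac12\omega(\xi,w)\right|\le C_0r^2\right\}\lesssim\min\left\{1,\frac{r^2}{d_E(p,q)}\right\}.
\end{equation}
Indeed, fix a small constant $c>0$. If $|w|\ge c\,d_E(p,q)$, then this set lies in a slab of width $\lesssim r^2/d_E(p,q)$. On a sphere of dimension at least $2$, the measure of a slab is bounded by a constant times its width. If $|w|<c\,d_E(p,q)$, then $|t-\tau+\frac12\omega(\xi,w)|\ge d_E(p,q)/2$, so the set is empty unless $d_E(p,q)\le2C_0r^2$.

By \eqref{annuli} and \eqref{band}, $\int N_r(p,\xi)\,d\varsigma(\xi)\lesssim r^{\Psi(\beta)}\log(1/r)$. By Chebyshev's inequality and the Borel--Cantelli lemma, $\varsigma$-almost every $\xi$ satisfies $N_r(p,\xi)\le r^\gamma$ for all small dyadic $r$. It remains to show that preimages of $\varsigma$-null sets under the map $V\mapsto\Sigma_Vz$ are $\munm$-null.

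We first check that every $\xi\in\mathbb S\setminus\{-z\}$ is in the image of this map. The vectors $x=(z+\xi)/2\ne0$ and $x'=(z-\xi)/2$ are orthogonal. Let $x''$ be the projection of $x'$ onto the complex subspace $(\C x)^\perp$. Choose an isotropic $(n-1)$-dimensional subspace of $(\C x)^\perp$ containing $ix''$, and let $V'$ be any $(m-1)$-dimensional subspace of it. Then $V=\R x\oplus V'$ is isotropic. For $v\in V'$ we have $\langle x',v\rangle=\langle x'',v\rangle=-\omega(ix'',v)=0$. So $x\in V$ and $x'\in V^\perp$, which gives $\Sigma_Vz=x-x'=\xi$.

By Sard's theorem, the map is therefore a submersion at some point. It is real analytic, and $\Gh$ is connected, being an orbit of $U(n)$. Hence its critical set is $\munm$-null. Away from the critical set it is a submersion, so preimages of null sets are null.
\end{proof}

\begin{proposition}\label{propH}
Let $\mu$ be a $\beta$-measure with $0<\beta\le k+1$. Then $\dim_{\Hn}P_V(\supp\mu)\ge\Psi(\beta)$ for almost every $V$.
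\end{proposition}

\begin{proof}
If $\supp\mu\subseteq Z$, then every $P_V$ fixes $\supp\mu$, and $\dim_{\Hn}\supp\mu=2\dim_E\supp\mu\ge2\beta$. So we may assume that there is a point $p_0=(z_0,t_0)\in\supp\mu$ with $z_0\ne0$. By \eqref{sphere}, almost every $W$ satisfies $\pi_Wz_0\ne0$. The set of such $W$ is covered by countably many of the neighborhoods $\mathcal U$ from Lemma~\ref{far}, so it suffices to treat almost every $V$ in one of them. Let $\varepsilon$ be the corresponding constant. We replace $\mu$ by its restriction to a Euclidean ball about $p_0$ of radius less than $\min\{\varepsilon,|z_0|,\frac12\}$. Fix $0<\gamma<\Psi(\beta)$.

Let $p,q\in\supp\mu$, and put $\xi=(z+\zeta)/2$, so that $|\xi-z_0|\le\varepsilon$. Suppose that $d_{\Hn}(P_Vp,P_Vq)\le r\le1$. By \eqref{formula},
\begin{equation}\label{collision}
|\pi_{V^\perp}w|\le r,\qquad|h(p,q)+\omega(\pi_V\xi,w)|\le r^2,\qquad|h(p,q)|\le Cr,
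\end{equation}
where the third inequality follows from the first two, since $\omega(\pi_V\xi,w)=\omega(\pi_V\xi,\pi_{V^\perp}w)$.

\emph{Distant pairs.} Let $F_r(p,V)$ be the $\mu$-measure of the set of $q$ that satisfy \eqref{collision} and $|w|\ge r/\varepsilon$. For a fixed pair with $|w|\ge r/\varepsilon$, apply Lemma~\ref{far} with
\[ e=\frac w{|w|},\qquad c=\frac{h(p,q)}{|w|},\qquad\kappa=\frac r{|w|},\qquad\rho=\frac{r^2}{|w|}. \]
It shows that the set of $V\in\mathcal U$ satisfying \eqref{collision} has measure $\lesssim r\,(r/|w|)^k$. This set is empty unless $|h(p,q)|\le Cr$. So for small $r$, Lemma~\ref{Jbound} gives
\[ \int_{\mathcal U}\int F_r(p,V)\,d\mu(p)\,d\munm(V)\lesssim r\,J(Cr)\lesssim r^{\beta+1}\log^2(1/r). \]
Since $\gamma<\beta+1$, Chebyshev's inequality and the Borel--Cantelli lemma show that almost every $(p,V)$ with $V\in\mathcal U$ satisfies $F_r(p,V)\le r^\gamma$ for all small dyadic $r$.

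\emph{Nearby pairs.} If \eqref{collision} holds and $|w|<r/\varepsilon$, then $d_E(p,q)\lesssim r$ by \eqref{dE}. Also, as $\xi=z-w/2$,
\[ h(p,q)+\omega(\pi_V\xi,w)=t-\tau+\tfrac12\omega(\Sigma_Vz,w)-\tfrac12\omega(\pi_Vw,w), \]
and the last term is $O(r^2)$. Hence these points $q$ have total measure at most $N_r(p,\Sigma_Vz)$, provided $C_0$ is large enough.

Combining the two cases with Lemma~\ref{near} and Fubini's theorem, we find that for almost every $V\in\mathcal U$ and $\mu$-almost every $p$,
\[ P_{V\#}\mu\left(B_{\Hn}(P_Vp,r)\right)\le2r^\gamma\quad\text{for all small dyadic }r. \]
For such $V$, the mass distribution principle gives $\dim_{\Hn}P_V(\supp\mu)\ge\gamma$. Now let $\gamma\uparrow\Psi(\beta)$ along a sequence.
\end{proof}

\subsection{Proofs of the main theorems}
The quotient metric is singular on $Y_V$. The following slicing lemma shows that this matters only on the $t$-axis.

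\begin{lemma}\label{slice}
Let $A\subseteq\Hn\setminus Z$ be Borel. For almost every $V$, either $A\cap Y_V=\varnothing$ or $\dim_EP_V(A\cap Y_V)\le D(A)-m$.
\end{lemma}

\begin{proof}
Let $j\ge1$ be an integer, and let $\gamma\in[0,k-m+1]$ be rational with $\gamma>D(A)-m$. Put $K_j=\{p:|z|\ge1/j,\ |p|\le j\}$. Consider the pairs $(V,\nu)$ in which $\nu$ is a probability measure on $K_j$, $\nu(A\cap Y_V)=1$, and $P_{V\#}\nu$ gives mass at most $jr^\gamma$ to every open Euclidean ball of radius $r$. These pairs form a Borel set, where measures carry the weak topology. Its projection $\mathcal E_{j,\gamma}\subseteq\Gh$ is therefore analytic.

Every $V$ for which the conclusion fails lies in some $\mathcal E_{j,\gamma}$. If $D(A)<m$, this is seen by taking $\gamma=0$ and a point mass. Otherwise it follows from Lemma~\ref{lift} applied to $A\cap Y_V$, since $\Vp\cap Y_V$ has dimension $k-m+1$.

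Suppose that $\munm(\mathcal E_{j,\gamma})>0$. By the Jankov--von Neumann theorem we may choose $\nu=\nu_V$ measurably in $V\in\mathcal E_{j,\gamma}$. Put $\mu=\int_{\mathcal E_{j,\gamma}}\nu_V\,d\munm(V)$, which is a nonzero measure concentrated on $A\cap K_j$. A plate $\Pi=\Pi(p;a,b)$ can meet $K_j\cap Y_V$ only if $|z|\ge1/j-a$ and $|\pi_{iV}z|\le a$. By \eqref{sphere}, this happens for a set of $V$ of measure $\lesssim_ja^m$. So Lemma~\ref{cover} gives
\[ \mu(\Pi)\lesssim a^m(a/b)^{k-m}b^\gamma=(a/b)^kb^{\gamma+m}. \]
Restricting $\mu$ to a compact subset of $A$ of positive measure shows that $D(A)\ge\gamma+m$, a contradiction. Hence each of the countably many sets $\mathcal E_{j,\gamma}$ is null.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Exact}]
By Lemma~\ref{lift} and \eqref{comparison}, every $V$ satisfies $\dim_EP_V(A)\le D(A)$ and $\dim_{\Hn}P_V(A)\le\Psi(D(A))$. The reverse inequalities are trivial if $D(A)=0$. Otherwise they hold for almost every $V$ by Propositions~\ref{propE} and~\ref{propH}, applied along a sequence $\beta\uparrow D(A)$. The formula for $\dim_E\PR(A)$ follows because $\PR(A)=-P_V(-A)$.

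For the quotient metric, write
\[ \PR(A)=\PR(A\setminus Y_V)\ \cup\ \PR\big((A\setminus Z)\cap Y_V\big)\ \cup\ (A\cap Z), \]
and use \eqref{quotient}. The first set is disjoint from $Y_V$, so its quotient dimension is at most $D(-A)$. Apply Lemma~\ref{slice} to $-(A\setminus Z)$. It shows that, for almost every $V$, the second set is empty or has quotient dimension at most $D(-A)-m+1\le D(-A)$. The third set has quotient dimension exactly $2\dim_E(A\cap Z)$. Finally, $\dim_{\VH}\PR(A)\ge\dim_E\PR(A)=D(-A)$ for almost every $V$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{Right} and~\ref{Left}]
Frostman's lemma and Lemma~\ref{frostman} give
\begin{gather*}
D(A),\ D(-A)\ge\Phi(\dim_EA),\\
D(A)\ge\min\{\Psi^{-1}(\dim_{\Hn}A),\ k+1\}.
\end{gather*}
By Theorem~\ref{Exact}, the first line implies \eqref{rightE}. Then \eqref{rightH} follows from \eqref{comparison}, since $\Phi$ is nondecreasing. The second line implies \eqref{leftE}, and it implies \eqref{leftH} because $\Psi(k+1)=k+2$.

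If $\dim_EA>s_*$, then Lemma~\ref{frostman} provides $\beta$-measures on $A$ and on $-A$ with $\beta>k+1$. If $\dim_{\Hn}A>k+2$, it provides one on $A$. The statements on positive measure now follow from Proposition~\ref{propE}. Here we use that $\mathcal H^{k+2}_{d_{cc}}$ restricted to $\Vp$ is a Haar measure, and thus a positive multiple of Lebesgue measure.

It remains to prove sharpness. Fix $s\in[0,2n+1]$. Lemma~\ref{horizontal} gives a compact set $A_s$ with
\[ \dim_EA_s=s,\qquad\dim_{\Hn}A_s=\max\{s,2s-2n\}. \]
Its left translates have the same two dimensions. Since
\[ \Phi(s)=\min\left\{s,\ \tfrac12\big(\max\{s,2s-2n\}+k\big),\ k+1\right\}, \]
inequality \eqref{Dupper} shows that $D(g*A_s)\le\Phi(s)$ for every $g\in\Hn$. In particular, $A_s$ gives equality in the first inequality of \eqref{rightE}.

Now let $A=(-A_s)*(u,0)$. By Lemma~\ref{vertical}, we can choose $u\in\R^{2n}$ so that $\dim_{\Hn}A=\Psi(s)$, with $|u|$ so large that $A\cap Z=\varnothing$. We have $\dim_EA=s$ and $-A=(-u,0)*A_s$. By Theorem~\ref{Exact}, for almost every $V$,
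\[ \dim_E\PR(A)=\dim_{\VH}\PR(A)=D(-A)\le\Phi(s). \]
This gives equality in the rest of \eqref{rightE} and in \eqref{rightH}. The same set has $D(A)\le\min\{s,k+1\}$ by \eqref{Dupper}, so it gives equality in \eqref{leftH} and \eqref{leftE}. As $s$ ranges over $[0,2n+1]$, the value $\Psi(s)$ ranges over $[0,2n+2]$.
\end{proof}

\begin{remark}
The same proof gives $\dim_{\Hn}\PL(A)\ge\Psi(\Phi(\dim_EA))$ for almost every $V$, with equality for the sets $A_s$. The examples also show that the thresholds $s_*$ and $2n+2-m$ for positive measure cannot be lowered.
\end{remark}

\section{Nearby pairs in \texorpdfstring{$\He$}{the first Heisenberg group}}\label{first}

In this section we prove Lemma~\ref{near} for $n=1$. The sphere $\mathbb S$ is now a circle, so \eqref{band} fails for tangent slabs. We replace it by an $L^{6/5}$ estimate for the projections in the directions
\[ \Gamma(\theta)=(\cos\theta,\sin\theta,1),\qquad\theta\in[0,2\pi). \]
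Estimates of this kind are known. The method goes back to Wolff \cite{Wolff}, related bounds are in \cite{KOV,PYZ}, and a variable coefficient version is in \cite[Section~3]{HarrisPacking}. We derive the form that we need from the Bourgain--Demeter decoupling theorem for the cone \cite[Theorem~1.2]{BD}, which can be stated as follows after rescaling.

\begin{theorem}\label{decoupling}
Let $R\ge2$, and partition $[0,2\pi)$ into intervals $I$ of length $\sim R^{-1/2}$. Suppose that each $G_I\in L^6(\R^3)$ has Fourier support in the $1$-neighborhood of $\{\lambda\Gamma(\theta):\theta\in I,\ R/2\le|\lambda|\le2R\}$. Then for every $\epsilon>0$,
\[ \Big\|\sum_IG_I\Big\|_6\lesssim_\epsilon R^\epsilon\Big(\sum_I\|G_I\|_6^2\Big)^{1/2}. \]
\end{theorem}

\begin{lemma}\label{sine}
Let $0<\delta\le\frac12$, and let $\nu$ be a measure on the unit ball of $\R^3$ such that $\nu^*(\rho)\le M\rho$ for all $\rho\in[\delta,1]$. Then for every $\epsilon>0$,
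\[ \int_0^{2\pi}\!\!\int\nu\{y:|\langle\Gamma(\theta),x-y\rangle|\le\delta\}^{1/5}\,d\nu(x)\,d\theta\lesssim_\epsilon\delta^{-\epsilon}(M\delta)^{1/5}|\nu|. \]
\end{lemma}

\begin{proof}
Let $\nu_\theta$ be the image of $\nu$ under $x\mapsto\langle\Gamma(\theta),x\rangle$. Put $\psi_\delta=\delta^{-1}\psi(\cdot/\delta)$ and $F(\theta,v)=\nu_\theta*\psi_\delta(v)$. Partition $\R$ into intervals $Q$ of length $\delta$. For $v\in Q$ we have $\nu_\theta(3Q)\le\delta F(\theta,v)$. So the inner integral in the lemma is at most
\[ \sum_Q\nu_\theta(3Q)^{6/5}\le\delta^{1/5}\int F(\theta,v)^{6/5}\,dv. \]
It therefore suffices to show that $\|F\|_{6/5}\lesssim_\epsilon\delta^{-\epsilon}M^{1/6}|\nu|^{5/6}$ for every $\epsilon>0$.

A Littlewood--Paley decomposition gives $\psi_\delta=\sum_{1\le R\le2/\delta}K_R$, where each $K_R$ is real and even and $\|K_R\|_1\lesssim1$. Here $\widehat{K_1}$ is supported in $[-2,2]$, and $\widehat{K_R}$ is supported in $\{R/2\le|\lambda|\le2R\}$ for $R\ge2$. Put $F_R(\theta,\cdot)=\nu_\theta*K_R$. Since $\|K_1\|_{6/5}\lesssim1$ and $|\nu|\le M$, we have $\|F_1\|_{6/5}\lesssim|\nu|\le M^{1/6}|\nu|^{5/6}$.

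Let $R\ge2$, and let $g$ be a test function on $[0,2\pi)\times\R$. Fix a Schwartz function $\chi$ on $\R^3$ with $\chi\ge1$ on the unit ball and with Fourier support in the unit ball. For the intervals $I$ of Theorem~\ref{decoupling}, define
\[ G_I(x)=\chi(x)\int_I\big(g(\theta,\cdot)*K_R\big)\big(\langle\Gamma(\theta),x\rangle\big)\,d\theta,\qquad G=\sum_IG_I. \]
Writing $\widehat g$ for the Fourier transform in the second variable, we have
\[ \widehat{G_I}(\eta)=\frac1{2\pi}\int_I\int\widehat g(\theta,\lambda)\,\widehat{K_R}(\lambda)\,\widehat\chi(\eta-\lambda\Gamma(\theta))\,d\lambda\,d\theta. \]
So $G_I$ has the Fourier support required in Theorem~\ref{decoupling}. For fixed $\eta$, the set of $(\theta,\lambda)$ with $|\lambda|\ge R/2$ and $|\eta-\lambda\Gamma(\theta)|\le1$ has measure $\lesssim1/R$. Schur's test and Plancherel's theorem then give $\|G_I\|_2\lesssim R^{-1/2}\|g\|_{L^2(I\times\R)}$. We also have $\|G_I\|_\infty\lesssim R^{-1/2}\|g\|_{L^\infty(I\times\R)}$, because $|I|\sim R^{-1/2}$. By interpolation, the same bound holds in $L^6$.

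There are $\sim R^{1/2}$ intervals $I$, so Theorem~\ref{decoupling} and H\"older's inequality give
\[ \|G\|_6\lesssim_\epsilon R^{\epsilon+1/6}\Big(\sum_I\|G_I\|_6^6\Big)^{1/6}\lesssim R^{\epsilon-1/3}\|g\|_6. \]
Since $\nu^*(1/R)\lesssim M/R$, H\"older's inequality and \eqref{bernstein} yield
\[ \left|\iint F_R\,g\,dv\,d\theta\right|\le\int|G|\,d\nu\lesssim|\nu|^{5/6}(MR^2)^{1/6}\|G\|_6\lesssim_\epsilon R^\epsilon M^{1/6}|\nu|^{5/6}\|g\|_6. \]
By duality, $\|F_R\|_{6/5}\lesssim_\epsilon R^\epsilon M^{1/6}|\nu|^{5/6}$. Summing over $R$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{near} for $n=1$]
Parametrize $G_h(1,1)$ by $V=\R e^{i\theta/2}$ with $\theta\in[0,2\pi)$. Then $\mu_{1,1}$ corresponds to $d\theta/2\pi$, and $\Sigma_Vz=e^{i\theta}\overline z$. Let $r\le\frac12$, and choose a maximal $r$-separated set $\{p_j=(z_j,t_j)\}$ in $(\supp\mu,d_E)$. The balls $B_j=B_E(p_j,r)$ cover $\supp\mu$, and the balls $B_j'=B_E(p_j,(C_0+1)r)$ have bounded overlap. Define affine maps
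\[ T_j(z,t)=\frac1{C_1r}\left(-\tfrac i2z_j(z-z_j),\ t-t_j\right), \]
where $C_1\ge2C_0$ is a constant so large that every $T_j(B_j')$ lies in the unit ball. These maps satisfy
\[ \langle\Gamma(\theta),T_jp-T_jq\rangle=\frac1{C_1r}\left(t-\tau+\tfrac12\omega(e^{i\theta}\overline{z_j},w)\right). \]
Suppose that $p\in B_j$ and that $q$ is counted in $N_r(p,e^{i\theta}\overline z)$. Then $q\in B_j'$, and replacing $z$ by $z_j$ changes $\frac12\omega(e^{i\theta}\overline z,w)$ by at most $\frac12C_0r^2$. So with $\nu_j=T_{j\#}(\mu|_{B_j'})$,
\[ N_r(p,e^{i\theta}\overline z)\le\nu_j\{y:|\langle\Gamma(\theta),T_jp-y\rangle|\le r\}\qquad\text{for }p\in B_j. \]

Since $\supp\mu$ is compact and disjoint from $Z$, we have $|z_j|\sim1$. Thus $T_j^{-1}$ has Lipschitz constant $\lesssim r$. For $r\le\rho\le1$ it follows that
\[ \nu_j^*(\rho)\lesssim(r\rho)^\beta\le\max\{r^\beta,r^{2\beta-1}\}\,\rho=r^{\Psi(\beta)-1}\rho. \]
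Apply Lemma~\ref{sine} to each $\nu_j$, with $\delta=r$ and $M\sim r^{\Psi(\beta)-1}$, and sum over $j$. This gives
\[ \int_0^{2\pi}\!\!\int N_r(p,e^{i\theta}\overline z)^{1/5}\,d\mu(p)\,d\theta\lesssim_\epsilon r^{\Psi(\beta)/5-\epsilon}. \]
Hence the set of $(p,\theta)$ with $N_r(p,e^{i\theta}\overline z)>r^\gamma$ has measure $\lesssim_\epsilon r^{(\Psi(\beta)-\gamma)/5-\epsilon}$. For small $\epsilon$ this is summable over dyadic $r$, and the Borel--Cantelli lemma completes the proof.
\end{proof}

\section{Open questions}

\subsection*{Exceptional sets}
Theorem~\ref{Exact} says nothing about the dimension of the null set on which it fails. How large can $\{V:\dim_{\Hn}\PL(A)<\gamma\}$ be when $\gamma<\Psi(D(A))$? For $n=1$ and $\dim_\He A\le2$, a related estimate is given in \cite{FO}.

\subsection*{The critical dimension}
Suppose that $0<\mathcal H^{2n+2-m}_{d_{cc}}(A)<\infty$. Which geometric property of $A$ decides whether almost all of its left coset projections are null? The bound in Lemma~\ref{Jbound} loses logarithmic factors at $\beta=k+1$, so our argument does not reach this case.

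\appendix

\section{Sets with extremal Euclidean and Heisenberg dimensions}

Sets that attain either bound in \eqref{comparison} are known to exist \cite{BRSC,BTW}. We include a construction for the lower bound. We then show that generic right translates attain the upper bound, as the sharpness proof requires.

\begin{lemma}\label{horizontal}
For each $s\in[0,2n+1]$ there is a compact set $A_s\subseteq\Hn$ with $\dim_EA_s=s$ and $\dim_{\Hn}A_s=\max\{s,2s-2n\}$.
\end{lemma}

\begin{proof}
Suppose first that $s\le2n$. Choose $S\subseteq\mathbb N$ of density $s/(2n)$, taking $S=\mathbb N$ if $s=2n$. Let $A_s$ be the set of all infinite products
\[ (2^{-1}d_1,0)*(2^{-2}d_2,0)*\cdots,\qquad d_j\in\{0,1\}^{2n},\quad d_j=0\text{ for }j\notin S. \]
By the triangle inequality, the product of the factors after the $j$th has Kor\'anyi norm at most $\sqrt{2n}\,2^{-j}$. So the products converge uniformly, $A_s$ is compact, and it is covered by $2^{2n\,\#(S\cap[1,j])}$ Kor\'anyi balls of that radius. Hence $\dim_{\Hn}A_s\le s$. The image of $A_s$ under $(z,t)\mapsto z$ is the set of sums $\sum_j2^{-j}d_j$. This set has dimension $s$, by the mass distribution principle applied to independent uniform digits. So $\dim_EA_s\ge s$, and \eqref{comparison} forces equality in both bounds.

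Now let $s=2n+\alpha$ with $0<\alpha\le1$. Choose a compact set $F\subseteq[0,1]$ with Hausdorff and box dimension $\alpha$, and put $A_s=A_{2n}*(\{0\}\times F)$. Cover $A_{2n}$ by $\lesssim r^{-2n}$ Kor\'anyi balls of radius $r$, and $F$ by $r^{-2\alpha-o(1)}$ intervals of length $r^2$. Since $Z$ is central, this gives $\dim_{\Hn}A_s\le2n+2\alpha$. Every vertical line over $[0,1]^{2n}$ meets $A_s$ in a set containing a translate of $F$. So $\dim_EA_s\ge2n+\alpha$ by Eilenberg's inequality \cite[Theorem~7.7]{Mattila95}. Again \eqref{comparison} forces equality in both bounds.
\end{proof}

\begin{lemma}\label{vertical}
If $B\subseteq\Hn$ is compact, then $\dim_{\Hn}(B*(u,0))=\Psi(\dim_EB)$ for Lebesgue almost every $u\in\R^{2n}$.
\end{lemma}

\begin{proof}
Right translations are invertible affine maps, so the upper bound follows from \eqref{comparison}. For the lower bound, let $0<\beta<\dim_EB$, and let $\mu$ be a probability measure on $B$ with $\mu^*(r)\lesssim r^\beta$. Let $u$ range over a fixed ball $Q\subseteq\R^{2n}$, and put $g=(u,0)$. Then
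\[ (q*g)^{-1}*(p*g)=\big(w,\ h(p,q)+\omega(w,u)\big). \]
If this has Kor\'anyi norm at most $r\le\frac12$, then $d_E(p,q)\lesssim r$ by \eqref{dE}, and $|h(p,q)+\omega(w,u)|\le r^2$. The set of $u\in Q$ satisfying the last inequality has measure $\lesssim\min\{1,r^2/d_E(p,q)\}$. Indeed, as in \eqref{band}, either it lies in a slab of width $\lesssim r^2/d_E(p,q)$, or $|w|$ is much smaller than $d_E(p,q)$ and the set is empty unless $d_E(p,q)\lesssim r^2$. By \eqref{annuli},
\[ \int_Q(\mu\times\mu)\{(p,q):d_{\Hn}(p*g,q*g)\le r\}\,du\lesssim r^{\Psi(\beta)}\log(1/r). \]
So for each $0<\gamma<\Psi(\beta)$, the right translate of $\mu$ by $g$ has finite Kor\'anyi $\gamma$-energy for almost every $u\in Q$. Letting $\beta\uparrow\dim_EB$ proves the lemma.
\end{proof}

\end{document}
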